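\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand\bk{{\mathbf k}}
\newcommand\Q{{\mathbf Q}}
\newcommand\R{{\mathbf R}}
\newcommand\CC{{\mathbf C}}
\newcommand\PP{{\mathbf P}}
\newcommand\Sph{{\mathbf S}}
\newcommand\Hyp{{\mathbf H}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\cN{{\mathcal N}}
\newcommand\cY{{\mathcal Y}}
\newcommand\hh{\hat h}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Rea{Re}
\DeclareMathOperator\Ima{Im}

\title[Pinned distances in curved planes]{Pinned distances in curved planes:
a near-linear bound on the sphere and in the hyperbolic plane}
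\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

We prove that among any $n$ points of the sphere $\Sph^2$, or of the hyperbolic
plane $\Hyp^2$, there is one from which at least
$$n\,e^{-C\sqrt{\log n}}$$
distinct distances are seen, where $C$ is an absolute constant. A bound of this
form even holds at all but $o(n)$ of the points. Nothing is assumed about
separation or general position. This settles the weak pinned distance problem of
Erd\H os in both non-Euclidean planes. The exponent $1$ is optimal, since each
vertex of a regular $n$-gon sees $\lfloor n/2\rfloor$ distances.

Erd\H os \cite{erdos46,erdos57} raised these questions in the Euclidean plane.
For the total number of distances, Guth and Katz \cite{gk} obtained the lower
bound $cn/\log n$. It was carried over to $\Sph^2$ and $\Hyp^2$ by Tao \cite{tao}
and by Rudnev and Selig \cite{rs}, then to some hyperbolic surfaces by Lu and Meng
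\cite{lm}. That method does not produce distances with a common endpoint, or
\emph{pin}. Incidence arguments do, and some of them adapt to the sphere (see for
instance the count of isosceles triangles in \cite{char}). But even in the
Euclidean plane, the approach of Solymosi and T\'oth \cite{st} stopped at the
exponent $0.8641\ldots$ of Katz and Tardos \cite{kt}. A recent preprint of OpenAI
\cite{openai} reaches $n^{1-o(1)}$ in the Euclidean plane, without an explicit
rate. It rests on the factorization of the squared distance as
$(z-w)(\bar z-\bar w)$, which is lost in non-zero curvature. Nor does
stereographic projection transfer the result, because it does not preserve the
centres of circles. We know of no earlier near-linear pinned bound for arbitrary
subsets of $\Sph^2$ or $\Hyp^2$.

We regard a point of a curved plane as a pair of points of the projective line,
so that a distance becomes a cross-ratio. This makes sense over every completion
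of a number field, $p$-adic or archimedean, and we use all of them together.
Several ideas come from \cite{openai}: passing to a number field, reading the
product formula as an identity for the overlaps of cells, comparing a distance
class with the whole set through a variance, and treating small cells as smaller
instances of the problem. No result of that paper is used. The ingredients added
here are a lower bound for the heights of cross-ratios, a coordinate in which all
the heights are controlled at once, a localization of overlaps by Ptolemy's
inequality, and a descent which loses only a constant factor at each step. The
last one gives the explicit rate.

\tableofcontents

\section{From distances to cross-ratios}\label{sec:statements}

This section puts the two geometries in a common projective form and states the
results. Throughout the paper, $f\ll g$ means $f\le Cg$ with $C$ absolute. In
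particular no constant depends on a field or on its degree.

\subsection{Points with two ends}

Let $\bk$ be a field of characteristic $0$.

\begin{definition}
A \emph{configuration} over $\bk$ is a finite set $P$ of ordered pairs
$x=(a_x,b_x)$ of points of $\PP^1(\bk)$, such that the $2|P|$ \emph{ends} $a_x$,
$b_x$ are pairwise distinct. For $x\ne y$ in $P$ we put
$$\tau(x,y)=\frac{(a_x-a_y)(b_x-b_y)}{(a_x-b_y)(b_x-a_y)}.$$
\end{definition}

This cross-ratio is invariant under M\"obius maps. It is different from $0$, $1$
and $\infty$, and it satisfies
\begin{equation}\label{eq:oneminus}
1-\tau(x,y)=-\frac{(a_x-b_x)(a_y-b_y)}{(a_x-b_y)(b_x-a_y)}.
\end{equation}

Two examples concern us. To a point $z$ of the upper half-plane we attach
$(z,\bar z)$. For two points $z$, $w$ at hyperbolic distance $d$, we find
$$\tau=\frac{|z-w|^2}{|z-\bar w|^2}=\tanh^2(d/2).$$
To a point of the unit sphere, with stereographic coordinate $z$, we attach the
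pair $(z,-1/\bar z)$ formed by the point and its antipode. A set without
antipodal pairs then gives a configuration, and
$$\tau=-\frac{|z-w|^2}{|1+z\bar w|^2}=-\tan^2(d/2).$$

\begin{definition}
A \emph{circle} of centre $x\in P$ and \emph{radius} $\tau$ is a non-empty set of
the form $\{y\in P\setminus\{x\}:\tau(x,y)=\tau\}$. We denote by $D_x(P)$ the
number of circles of centre $x$. When $|P|\ge2$, we set
$$D(P)=\max_{x\in P}D_x(P),\qquad K(P)=\frac{|P|}{D(P)}.$$
\end{definition}

\subsection{The results}

Everything follows from a statement about configurations.

\begin{theorem}\label{the:config}
There is an absolute constant $C$ such that every configuration $P$ of $n\ge2$
elements, over any field of characteristic $0$, satisfies
$$D(P)\ge n\,e^{-C\sqrt{\log n}}.$$
\end{theorem}

It is proved in section \ref{sec:descent}. Here is its geometric form.

\begin{theorem}\label{the:main}
There is an absolute constant $C$ with the following property. Let $P$ be a set
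of $n\ge2$ points of $\Sph^2$ or of $\Hyp^2$, and let $D\ge1$. Then at most
$D\,e^{C\sqrt{\log n}}$ points of $P$ determine $D$ or fewer distinct distances
to the other points of $P$.

In particular, some point determines at least $n\,e^{-C\sqrt{\log n}}$ distances.
For each fixed $\varepsilon\in(0,1)$, all but at most $n^{1-\varepsilon+o(1)}$
points determine more than $n^{1-\varepsilon}$ distances.
\end{theorem}

\begin{proof}
Let $B$ be the set of points which determine at most $D$ distances. On the
sphere, remove one point from each antipodal pair contained in $B$. What remains
gives a configuration $B'$ with $|B'|\ge|B|/2$. Either $|B'|\le1$, or
$D(B')\le D$ and theorem \ref{the:config} gives $|B'|\le De^{C\sqrt{\log n}}$.
The factor $2$ is absorbed by enlarging $C$.
\end{proof}

\begin{cor}
The same holds on a complete hyperbolic surface $\Sigma$ of finite area, with $C$
depending on $\Sigma$.
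\end{cor}

\begin{proof}
It suffices to cover $\Sigma$ by finitely many sets which, for the distance of
$\Sigma$, are isometric to subsets of $\Hyp^2$. Small balls do this for any
compact part. A cusp has a neighbourhood isometric to the quotient of
$\{\Ima z\ge1\}$ by $z\mapsto z+1$. Cover its part $\{\Ima z\ge e\}$ by three
vertical strips of width $1/3$. Two points of one strip, with imaginary parts $y$
and $y'$, are within $|\log(y/y')|+1$ of each other in $\Hyp^2$, and an integer
translation does not bring them closer. A path between them which leaves the cusp
neighbourhood has length at least $\log y+\log y'\ge|\log(y/y')|+2$. So each
strip embeds isometrically.
\end{proof}

\section{The height of a configuration}\label{sec:heights}

From here until the final proof, $\bk$ is a number field and $P$ is a
configuration of $n$ elements over $\bk$. We write $D=D(P)$ and $K=n/D$, and we
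assume $K\ge8$. Note that $n\ge K$. The aim of this section is to show that a
single number measures the arithmetic size of both the cross-ratios and the ends.

\subsection{Places and chordal distances}

We use the elementary theory of heights, as in \cite[Chapter 1]{bg}. For a place
$v$ of $\bk$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of
$\Q$, and let $w_v=[\bk_v:\Q_v]/[\bk:\Q]$. Put $e_v=1$ if $v$ is archimedean and
$e_v=0$ otherwise. Then
$$\sum_v w_ve_v=1,\qquad \sum_vw_v\log|z|_v=0\quad(z\in\bk^*).$$
The Weil height $h(z)=\sum_vw_v\log^+|z|_v$ therefore satisfies
\begin{equation}\label{eq:weil}
h(1/z)=h(z),\qquad 2h(z)=\sum_vw_v\bigl|\log|z|_v\bigr|\qquad(z\in\bk^*).
\end{equation}
We also recall that $h(1-z)\le h(z)+\log2$. Finally, consider a non-zero
polynomial of bounded degree whose coefficients are fixed integer polynomials in
$z_1,\dots,z_r$. Its roots have height $\ll1+\sum h(z_i)$.

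On $\bk^2$, let $\|\cdot\|_v$ be the maximum norm if $v$ is finite and the
Euclidean norm if $v$ is archimedean. For points of $\PP^1(\bk)$ written in
homogeneous coordinates, we set
$$\delta_v(a,b)=\frac{|\det(a,b)|_v}{\|a\|_v\|b\|_v}\le1,\qquad
\lambda_v=-\log\delta_v,\qquad \hh(a)=\sum_vw_v\log\|a\|_v.$$
The chordal distance $\delta_v$ is ultrametric at finite places. We have
$0\le h\le\hh\le h+1$, with $h(\infty)=0$. The product formula, applied to
$\det(a,b)$, reads
\begin{equation}\label{eq:product}
\sum_vw_v\lambda_v(a,b)=\hh(a)+\hh(b)\qquad(a\ne b).
\end{equation}

\subsection{Cross-ratios cannot all be small}

The next lemma is in the spirit of the lower bounds for heights in \cite{zagier}.

\begin{lemma}\label{lem:four}
There is an absolute constant $\varepsilon_0>0$ such that, among any four
elements of $P$, two satisfy $h(\tau(x,y))>\varepsilon_0$.
\end{lemma}

\begin{proof}
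Let $X_x$ be the $2\times2$ matrix acting by $1$ on the line $a_x$ and by $-1$ on
the line $b_x$. Then $\frac12\tr X_x^2=1$, and
$$\tfrac12\tr(X_xX_y)=\frac{1+\tau(x,y)}{1-\tau(x,y)}\qquad(x\ne y).$$
Indeed, we may assume $x=(\infty,0)$, and then both sides equal
$(a_y+b_y)/(a_y-b_y)$. Four matrices of trace zero are linearly dependent. So the
symmetric $4\times4$ matrix $G$ with these entries is singular.

Embed $\bk$ in $\CC$ by means of an archimedean place. As $\Ima G$ is real
symmetric, we have $\Rea(u^*Gu)=u^*(\Rea G)u$ for $u\in\CC^4$. Hence $\Rea G$ is
not positive definite. Its diagonal entries are $1$, so another entry has
absolute value at least $1/3$. The real part of $(1+\tau)/(1-\tau)$ is
$(1-|\tau|^2)/|1-\tau|^2$. Thus one of the six cross-ratios satisfies
\begin{equation}\label{eq:near}
|1-\tau|_v^2\le3\,\bigl|1-|\tau|_v^2\bigr|.
\end{equation}

By the pigeonhole principle, one cross-ratio $\tau$ satisfies \eqref{eq:near} on
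a set of archimedean places of total weight at least $1/6$. Suppose that
$h(\tau)\le\varepsilon$. By \eqref{eq:weil}, the places where
$|\log|\tau|_v|>24\varepsilon$ have weight at most $1/12$. So
$|1-\tau|_v^2\le3(e^{48\varepsilon}-1)$ on a set of weight at least $1/12$, and
$$\varepsilon+\log2\ge h\Bigl(\frac1{1-\tau}\Bigr)
\ge\frac1{24}\log\frac1{3(e^{48\varepsilon}-1)}.$$
This is false when $\varepsilon$ is a small enough absolute constant.
\end{proof}

Consider the mean height
$$H=\frac1{n(n-1)}\sum_{x\ne y}h(\tau(x,y)).$$
Averaging the lemma over the four-element subsets of $P$ gives
$H\ge\varepsilon_0/6$. Additive constants can therefore be absorbed in multiples
of $H$.

\subsection{A good coordinate}

The number $H$ does not depend on the coordinate on $\PP^1$, but the heights of
the ends do. Two well-chosen pins will control half of the elements. The others
are controlled because three points of a circle determine its centre.

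\begin{proposition}\label{prop:coordinate}
After a M\"obius change of coordinate over $\bk$, every end $a$ of $P$ satisfies
$\hh(a)\ll H$.
\end{proposition}

\begin{proof}
Let $H(x)$ be the mean of $h(\tau(x,y))$ over $y\ne x$. By averaging, there are
$x_0\ne x_1$ with
$$h(\tau(x_0,x_1))+H(x_0)+H(x_1)\le3H.$$
For $y\notin\{x_0,x_1\}$ write $\tau_i=\tau(x_i,y)$, and call $y$ \emph{good} if
$h(\tau_0)+h(\tau_1)\le12H$. By Markov's inequality, at least $3n/4-2\ge n/2$
elements are good.

Choose the coordinate so that $x_0=(0,\infty)$ and $x_1=(1,\beta)$. Then
$\beta=1/\tau(x_0,x_1)$ and $a_y=\tau_0b_y$. By the definition of $\tau_1$, the
end $b_y$ is a root of
$$(1-\tau_0T)(\beta-T)-\tau_1(1-T)(\beta-\tau_0T).$$
The coefficient of $T^2$ is $\tau_0(1-\tau_1)\ne0$. So both ends of a good
element have height $\ll1+H\ll H$.

Now let $x$ be any element of $P$. There are at least $n/2-1>2D$ good elements
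other than $x$. Three of them lie on one circle of centre $x$; let $\tau$ be its
radius. Let $g$ be the M\"obius map which is multiplication by $\tau$ in a
coordinate where $x=(0,\infty)$. As $\tau\ne1$, its fixed points are exactly
$a_x$ and $b_x$. It sends $b_y$ to $a_y$ for each of our three good elements $y$.
These three conditions determine $g$, and give it a matrix whose entries are
fixed integer polynomials in the six ends. The finite fixed points of $g$ are the
roots of a non-zero polynomial of degree at most $2$, with coefficients linear in
these entries. Hence $a_x$ and $b_x$ have height $\ll H$.
\end{proof}

We keep this coordinate. For a suitable absolute constant $c_1\in(0,1]$, the
number $L=H/c_1$ satisfies
\begin{equation}\label{eq:L}
L\ge1,\qquad \hh(a)\le L\ \text{ for every end $a$ of $P$}.
\end{equation}

\section{Discs at every place}\label{sec:discs}

We now interpret $\lambda_v(a,b)$ as the amount of discs which contain both $a$
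and $b$. The product formula then becomes a counting identity.

\subsection{A measure on discs}

\begin{fact}\label{fact:discs}
For each place $v$ there is a measure space $(\cZ_v,\omega_v)$ as follows. Each
element $Z$, called a \emph{disc}, determines a subset of $\PP^1(\bk)$, also
written $Z$, and a \emph{depth} $r(Z)\ge0$. Moreover:
\begin{enumerate}
\item $\omega_v\{Z:a,b\in Z\}=\lambda_v(a,b)$ for $a\ne b$;
\item if $a,b\in Z$, then $\lambda_v(a,b)\ge r(Z)$;
\item $\omega_v\{Z:a\in Z,\ r(Z)\le R\}\le R+2e_v$ for all $a$ and all $R\ge0$.
\end{enumerate}
\end{fact}

At a finite place, the relation $\lambda_v(a,b)\ge r$ is an equivalence relation
for each $r>0$. Its classes are the discs of depth $r$. We take the counting
measure on them and integrate with respect to $dr$. The three properties are then
immediate. At an archimedean place the discs are spherical caps, and the first
property is a form of Crofton's formula. We give this computation in the annex.

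Let $\cZ$ be the disjoint union of the $\cZ_v$, with the measure
$\omega=\sum_vw_v\omega_v$. By \eqref{eq:product} and \eqref{eq:L}, two distinct
ends satisfy
\begin{equation}\label{eq:pair}
\omega\{Z:a,b\in Z\}=\hh(a)+\hh(b)\le2L.
\end{equation}
Put $\sigma_x(Z)=\mathbf 1_Z(a_x)-\mathbf 1_Z(b_x)$. The norms of the homogeneous
coordinates cancel in a cross-ratio, so that
\begin{equation}\label{eq:signed}
-\log|\tau(x,y)|_v=\int_{\cZ_v}\sigma_x\sigma_y\,d\omega_v\qquad(x\ne y).
\end{equation}
Together with \eqref{eq:weil} and \eqref{eq:pair}, this shows that
$h(\tau(x,y))\le4L$ for all $x\ne y$.

\begin{definition}
The \emph{mass} $\mu(Z)$ of a disc is the proportion of the $2n$ ends of $P$
which lie in it. An element of $P$ \emph{touches} $Z$ if at least one of its ends
lies in $Z$.
\end{definition}

At most $2n\mu(Z)$ elements touch $Z$. Let $a$ be an end and let $\theta\ge1/n$.
A disc which contains $a$ and has mass greater than $\theta$ contains at least
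$n\theta$ other ends. Summing \eqref{eq:pair} over $b$, we get
\begin{equation}\label{eq:massive}
\omega\{Z:a\in Z,\ \mu(Z)>\theta\}\le4L/\theta .
\end{equation}

\subsection{Where two elements meet}

We would like the discs touched by both $x$ and $y$ to lie in a set of measure
$\ll L$ which depends only on $x$ and $\tau(x,y)$. The obstacle is that the two
ends of one element may be $v$-adically close. We measure this by
$p_v(x)=\lambda_v(a_x,b_x)$.

\begin{lemma}\label{lem:ptolemy}
Let $x\ne y$, let $a$ be an end of $x$ and let $b$ be an end of $y$. Then
$$\lambda_v(a,b)\le p_v(x)+p_v(y)+\bigl|\log|\tau(x,y)|_v\bigr|+e_v .$$
\end{lemma}

\begin{proof}
Write $\tau=\tau(x,y)$ and
\begin{gather*}
U_0=\delta_v(a_x,b_x)\delta_v(a_y,b_y),\\
U_1=\delta_v(a_x,a_y)\delta_v(b_x,b_y),\qquad
U_2=\delta_v(a_x,b_y)\delta_v(b_x,a_y).
\end{gather*}
Then $|\tau|_v=U_1/U_2$, and $|1-\tau|_v=U_0/U_2$ by \eqref{eq:oneminus}. The
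triangle inequality gives Ptolemy's inequality in the form
$$U_0\le2^{e_v}\max(U_1,U_2)=2^{e_v}e^{|\log|\tau|_v|}\min(U_1,U_2).$$
All chordal distances are at most $1$, so $\min(U_1,U_2)\le\delta_v(a,b)$. It
remains to take logarithms.
\end{proof}

\begin{definition}
The \emph{core} of a disc $Z\in\cZ_v$ is
$$S_Z=\{x\in P: x\text{ touches }Z\text{ and }4p_v(x)\le r(Z)\}.$$
If $\tau$ is the radius of a circle of centre $x$, we set
$$\cN(x,\tau)=\bigcup_v\bigl\{Z\in\cZ_v: x\text{ touches }Z\text{ and }
r(Z)\le2\bigl|\log|\tau|_v\bigr|+2e_v\bigr\}.$$
\end{definition}

Cores have the property we wanted, and little is lost by passing to the core of a
disc of small mass.

\begin{proposition}\label{prop:core}
The following hold.
\begin{enumerate}
\item If $x\ne y$ both belong to $S_Z$, then $Z\in\cN(x,\tau(x,y))$.
\item We have $\omega(\cN(x,\tau))\le40L$.
\item For $\theta>0$, let $\mathcal E_\theta(x,y)$ be the set of discs $Z$ of
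mass at most $\theta$ which are touched by both $x$ and $y$, and for which
$\{x,y\}\not\subset S_Z$. Then
$$\frac1{n^2}\sum_{x\ne y}\omega(\mathcal E_\theta(x,y))\le80\,\theta L.$$
\end{enumerate}
\end{proposition}

\begin{proof}
If $x,y\in S_Z$, then fact \ref{fact:discs}(2) and lemma \ref{lem:ptolemy} give
$$r(Z)\le\tfrac12r(Z)+\bigl|\log|\tau(x,y)|_v\bigr|+e_v,$$
which is the first point. For the second, apply fact \ref{fact:discs}(3) to both
ends of $x$:
$$\omega(\cN(x,\tau))\le2\sum_vw_v\bigl(2\bigl|\log|\tau|_v\bigr|+4e_v\bigr)
=8h(\tau)+8\le40L.$$
In the same way, the discs touched by $x$ whose core does not contain $x$ have
measure at most
$$2\sum_vw_v(4p_v(x)+2e_v)\le16L+4\le20L.$$
Such a disc, if its mass is at most $\theta$, is touched by at most $2n\theta$
elements $y$. Summing over $x$, and then exchanging the roles of $x$ and $y$, we
obtain the third point.
\end{proof}

\section{Discs, heavy and light}\label{sec:light}

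Let $A\ge1$ be an absolute constant, to be chosen in proposition
\ref{prop:light}, and assume $K\ge A$. Put $m=A/K$, so that $m\ge1/n$. We call a
disc \emph{light} if its mass is at most $m$, and \emph{heavy} otherwise. The set
$\cZ^+$ of heavy discs has finite measure by \eqref{eq:massive}. We shall show
that light discs account for a fixed share of \eqref{eq:pair}. The relevant
quantity is
$$M=\frac1{n^2}\sum_{x\ne y}\omega\{Z\text{ light}: x\text{ and }y
\text{ touch }Z\}.$$

\subsection{Circles seen from the heavy discs}

For a non-empty set $F\subset P$, let $\alpha_F(Z)$ be the proportion of the
$y\in F$ with $a_y\in Z$, and let $\beta_F(Z)$ be the proportion with $b_y\in Z$.
If $M$ is small, these two functions nearly agree on heavy discs when $F$ is a
typical circle. The argument is a variance computation, like the one in
\cite{openai}, and is a finite relative of the equidistribution of points of
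small height \cite{bilu}.

\begin{lemma}\label{lem:variance}
Let $V=M+10L/A$. For every $x\in P$,
$$\sum_F\frac{|F|}n\int_{\cZ^+}(\alpha_F-\beta_F)^2\,d\omega\le4V,$$
where $F$ runs over the circles of centre $x$.
\end{lemma}

\begin{proof}
Add the singleton $\{x\}$ to the list of circles. We get a partition of $P$ into
at most $2D$ classes $F$. Write $\mathbb E$ for the average over these classes
with weights $|F|/n$, so that $\mathbb E\,\frac12(\alpha_F+\beta_F)=\mu$. Let
$\bar h\le L$ be the mean of $\hh$ over the $2n$ ends.

Expand $\alpha_F^2$ as a sum over pairs of elements of $F$. Use \eqref{eq:pair}
off the diagonal and \eqref{eq:massive} on it. Since $\hh\ge0$, this gives
$$\int_{\cZ^+}\alpha_F^2\,d\omega\le\frac2{|F|}\sum_{y\in F}\hh(a_y)
+\frac{4L}{m|F|}.$$
The same holds for $\beta_F$, with $b_y$ in place of $a_y$. As $mn=AD$, averaging
yields
\begin{equation}\label{eq:upper}
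\mathbb E\int_{\cZ^+}\tfrac12(\alpha_F^2+\beta_F^2)\,d\omega
\le2\bar h+\frac{8L}A.
\end{equation}

Next expand $\mu^2$ as a sum over pairs of ends, and drop the diagonal:
$$\int_{\cZ^+}\mu^2\,d\omega\ge\frac1{4n^2}\sum_{a\ne b}
\Bigl(\hh(a)+\hh(b)-\omega\{Z\text{ light}:a,b\in Z\}\Bigr).$$
The heights contribute $2\bar h(1-\frac1{2n})\ge2\bar h-L/n$. In the subtracted
term, the pairs of ends of two distinct elements contribute at most $M$. The $2n$
ordered pairs formed by the two ends of one element contribute at most $L/n$.
Since $n\ge A$, we obtain
\begin{equation}\label{eq:lower}
\int_{\cZ^+}\mu^2\,d\omega\ge2\bar h-M-\frac{2L}A.
\end{equation}

Subtracting \eqref{eq:lower} from \eqref{eq:upper}, we find
$$\mathbb E\int_{\cZ^+}\tfrac12\bigl((\alpha_F-\mu)^2+(\beta_F-\mu)^2\bigr)
\,d\omega\le V.$$
We conclude with $(\alpha_F-\beta_F)^2\le2(\alpha_F-\mu)^2+2(\beta_F-\mu)^2$.
\end{proof}

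\subsection{Light discs cannot be neglected}

By \eqref{eq:signed}, the height of the radius of a circle is produced by the
difference $\alpha_F-\beta_F$. On average that height is comparable to $L$. So
the difference cannot be too small.

\begin{proposition}\label{prop:light}
There are absolute constants $A\ge1$ and $c_2>0$ such that $M\ge c_2L$ whenever
$K$ exceeds an absolute constant.
\end{proposition}

\begin{proof}
Put $\kappa=c_1/160$ and assume $K\ge1/\kappa$. Let $F$ be a circle of centre $x$
and radius $\tau$. Let $\cY$ be the set of heavy discs which are touched by $x$
and which either have mass greater than $\kappa$ or belong to $\cN(x,\tau)$. By
\eqref{eq:massive} and proposition \ref{prop:core}(2),
$$\omega(\cY)\le8L/\kappa+40L\le48L/\kappa .$$
Let $y\in F$, and let $Z\notin\cY$ be touched by both $x$ and $y$. Then either
$Z$ is light, or it has mass at most $\kappa$ and lies outside $\cN(x,\tau)$. In
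the second case $Z\in\mathcal E_\kappa(x,y)$, by proposition \ref{prop:core}(1).
So these discs have measure at most
$$\rho(x,y)=\omega\{Z\text{ light}:x\text{ and }y\text{ touch }Z\}
+\omega(\mathcal E_\kappa(x,y)).$$

The left side of \eqref{eq:signed} is the same for all $y\in F$, and the mean of
$\sigma_y$ over $F$ is $\alpha_F-\beta_F$. At each place, split the integral in
\eqref{eq:signed} along $\cY$, average over $y\in F$, and take absolute values.
Summing over the places with the weights $w_v$, we get
\begin{align*}
2h(\tau)&\le\int_{\cY}|\alpha_F-\beta_F|\,d\omega
+\frac1{|F|}\sum_{y\in F}\rho(x,y)\\
&\le\Bigl(\frac{48L}\kappa\int_{\cZ^+}(\alpha_F-\beta_F)^2\,d\omega\Bigr)^{1/2}
+\frac1{|F|}\sum_{y\in F}\rho(x,y).
\end{align*}
Multiply by $|F|/n^2$ and sum over all centres and all circles. The left side
becomes $2H(n-1)/n\ge H=c_1L$. On the right we use the Cauchy--Schwarz
inequality, lemma \ref{lem:variance} and proposition \ref{prop:core}(3). This
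gives
$$c_1L\le\Bigl(\frac{192\,LV}\kappa\Bigr)^{1/2}+M+80\kappa L.$$
Now $80\kappa=c_1/2$ and $M\le V$, so
$$\frac{c_1}2\le\Bigl(\frac{192}\kappa\cdot\frac VL\Bigr)^{1/2}+\frac VL.$$
Hence $V\ge2c_2L$, where $c_2\in(0,1)$ depends only on $c_1$, and in particular
not on $A$. We choose $A=10/c_2$. Then $M=V-10L/A\ge c_2L$.
\end{proof}

\section{The descent}\label{sec:descent}

We now find, in the core of a light disc, a much smaller configuration which
still has few circles. Repeating this proves the theorem.

\subsection{One step}

\begin{proposition}\label{prop:descent}
There is an absolute constant $C_0\ge8$ with the following property. If $P$ is a
configuration over a number field and $K(P)\ge C_0$, then some $P'\subset P$
satisfies
$$2\le|P'|\le\frac{C_0|P|}{K(P)},\qquad K(P')\ge\frac{K(P)}{C_0}.$$
\end{proposition}

\begin{proof}
We keep the notation of the previous sections, and we count in turn the pairs and
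the circles in the cores. By proposition \ref{prop:light}, and by proposition
\ref{prop:core}(3) with $\theta=m=A/K$,
\begin{equation}\label{eq:pairs}
\int_{\cZ\setminus\cZ^+}|S_Z|\bigl(|S_Z|-1\bigr)\,d\omega
\ge n^2(M-80mL)\ge\tfrac12c_2n^2L,
\end{equation}
provided that $C_0$ is large enough. This integral is finite by \eqref{eq:pair}.

For $S\subset P$, let $N(S)=\sum_{x\in S}D_x(S)$. A pair (centre $x$, radius
$\tau$) can contribute to $N(S_Z)$ only if $Z\in\cN(x,\tau)$, by proposition
\ref{prop:core}(1). There are at most $nD$ such pairs in $P$. So proposition
\ref{prop:core}(2) gives
\begin{equation}\label{eq:circles}
\int_{\cZ}N(S_Z)\,d\omega\le40\,nDL=\frac{40\,n^2L}K.
\end{equation}

Put $C_1=100/c_2$. Comparing \eqref{eq:pairs} and \eqref{eq:circles}, we find a
light disc whose core $S$ satisfies
$$|S|\ge2,\qquad N(S)\le C_1|S|^2/K.$$
As $N(S)\ge|S|$, we have $|S|\ge K/C_1$, which is at least $4$ if $C_0\ge4C_1$.
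Let $P'$ be the set of $x\in S$ with $D_x(S)\le2C_1|S|/K$. By Markov's inequality
$|P'|\ge|S|/2\ge2$. Hence
$$D(P')\le2C_1|S|/K\le4C_1|P'|/K,$$
that is, $K(P')\ge K/(4C_1)$. Finally the disc is light, so
$|P'|\le|S|\le2nm=2An/K$. It is enough to require also that $C_0\ge2A$.
\end{proof}

\subsection{Counting the steps}

\begin{proof}[Proof of theorem \ref{the:config}]
Let $P$ be a configuration over a field of characteristic $0$. Choose a
coordinate in which no end is $\infty$. The ends and the inverses of their
pairwise differences generate a finitely generated $\Q$-algebra, which contains
all the $\tau(x,y)$. Its quotient by a maximal ideal is a number field. There the
ends remain distinct and equal cross-ratios remain equal. So $n$ is unchanged and
$D(P)$ does not increase. We may therefore assume that $P$ is defined over a
number field.

Let $J\ge0$ be the integer with $C_0^J\le K(P)<C_0^{J+1}$. Proposition
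\ref{prop:descent} can be applied $J$ times. It gives configurations
$P=P_0\supset P_1\supset\dots\supset P_J$, each with at least two elements, such
that
$$K(P_j)\ge C_0^{J-j},\qquad |P_{j+1}|\le C_0^{-(J-j-1)}|P_j|\qquad(0\le j<J).$$
Multiplying these inequalities, we get $n\ge C_0^{J(J-1)/2}$. Thus
$J+1\ll\sqrt{\log n}$, and
$$\frac n{D(P)}=K(P)<C_0^{J+1}\le e^{C\sqrt{\log n}}.\qedhere$$
\end{proof}

\section*{Conclusion}

The exponent in the pinned distance problem is $1$ on the sphere and in the
hyperbolic plane. The exact order of growth remains open, and we end with three
questions.

The first is whether the factor $e^{-C\sqrt{\log n}}$ can be removed. In the
Euclidean plane the square grid rules out a linear bound. We know of no such
example in non-zero curvature, where even the order of the total number of
distances is undetermined \cite[Problem 11]{sheffer}. Our loss has one source:
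each step of the descent divides $K$ by a constant, while we can only guarantee
that it divides $n$ by about $K$.

The second concerns isosceles triangles. Do $n$ points of $\Sph^2$ or $\Hyp^2$
span at most $n^{2+o(1)}$ of them? This would imply the pinned bound
$n^{1-o(1)}$. Our argument does not give it, because it assumes that all the pins
have few circles, whereas the triangles could come from a sparse set of pairs.

The third is what happens in $\Sph^3$ and $\Hyp^3$. A point is then no longer a
pair of points of a projective line, and another description of the distance
would be needed.

\section*{Annex: Proof of fact \ref{fact:discs} at an archimedean place}

The place $v$ embeds $\PP^1(\bk)$ in $\PP^1(\CC)$, which we identify with the
unit sphere of $\R^3$. If $\vartheta$ is the angle between $a$ and $b$, then
$\delta_v(a,b)=\sin(\vartheta/2)$. Let $du$ be the uniform probability measure on
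the sphere, and recall that $a\cdot u$ is uniformly distributed in $[-1,1]$. For
a unit vector $u$ and $s>0$, we set
$$Z(u,s)=\{a:a\cdot u>\tanh s\},\qquad r=\log\cosh s,\qquad
d\omega_v=4\cosh^2s\,ds\,du.$$

\begin{proof}
The angular radius of $Z(u,s)$ is less than $\pi/2$ and its sine is $1/\cosh s$.
So two points of this cap satisfy $\delta_v\le1/\cosh s$, which is the second
property.

For the third, define $s_0\ge0$ by $\log\cosh s_0=R$, so that $s_0\le R+\log2$.
The measure to be bounded is
$$\int_0^{s_0}2\cosh^2s\,(1-\tanh s)\,ds=\int_0^{s_0}(1+e^{-2s})\,ds
\le s_0+\tfrac12\le R+2.$$

The first property follows from Crofton's formula in hyperbolic $3$-space (see
\cite{robertson}), whose short proof we recall in order to fix the constant. Take
the hyperboloid model for the form $-p_0^2+p_1^2+p_2^2+p_3^2$, with base point
$o=(1,0)$. Oriented planes correspond to the unit spacelike vectors
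$\nu=(\sinh s,\,u\cosh s)$, $s\in\R$. The measure $4\cosh^2s\,ds\,du$ is a
multiple of the volume on this quadric. So it is invariant under isometries and
under $\nu\mapsto-\nu$. Its restriction $\omega_v$ to $s>0$ is thus an invariant
measure on unoriented planes.

Let $a_t=(\cosh t,\,a\sinh t)$ be the point at distance $t$ from $o$ in the
direction $a$. The plane $(u,s)$ separates $o$ from $a_t$ exactly when
$(a\cdot u)\tanh t>\tanh s$. These planes have measure
$$\int_0^t2\cosh^2s\,\Bigl(1-\frac{\tanh s}{\tanh t}\Bigr)\,ds=t.$$
By invariance, the measure of the planes separating any two points is their
distance $d$. Almost every plane either leaves $o$, $a_t$, $b_t$ on one side, or
separates one of them from the other two. So the planes separating $o$ from both
$a_t$ and $b_t$ have measure
$$\tfrac12\bigl(d(o,a_t)+d(o,b_t)-d(a_t,b_t)\bigr)=t-\tfrac12d(a_t,b_t).$$
As $t\to\infty$, these sets of planes increase to $\{(u,s):a,b\in Z(u,s)\}$.
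Finally $\cosh d(a_t,b_t)=1+2\sinh^2t\,\sin^2(\vartheta/2)$, so their measure
tends to $-\log\sin(\vartheta/2)=\lambda_v(a,b)$.
\end{proof}

\begin{thebibliography}{Ope26}

\bibitem[Bil97]{bilu} Yu. Bilu, \emph{Limit distribution of small points on
algebraic tori}, Duke Math. J. \textbf{89} (1997), 465--476.

\bibitem[BG06]{bg} E. Bombieri and W. Gubler, \emph{Heights in Diophantine
geometry}, Cambridge University Press, 2006.

\bibitem[Cha12]{char} M. Charalambides, \emph{A note on distinct distance
subsets}, arXiv:1211.1776.

\bibitem[Erd46]{erdos46} P. Erd\H os, \emph{On sets of distances of $n$ points},
Amer. Math. Monthly \textbf{53} (1946), 248--250.

\bibitem[Erd57]{erdos57} P. Erd\H os, \emph{Some unsolved problems}, Michigan
Math. J. \textbf{4} (1957), 291--300.

\bibitem[GK15]{gk} L. Guth and N. H. Katz, \emph{On the Erd\H os distinct
distances problem in the plane}, Ann. of Math. \textbf{181} (2015), 155--190.

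\bibitem[KT04]{kt} N. H. Katz and G. Tardos, \emph{A new entropy inequality for
the Erd\H os distance problem}, Contemp. Math. \textbf{342} (2004), 119--126.

\bibitem[LM20]{lm} Z. Lu and X. Meng, \emph{Erd\H os distinct distances in
hyperbolic surfaces}, arXiv:2006.16565.

\bibitem[Ope26]{openai} OpenAI, \emph{The weak pinned planar distance theorem},
preprint, 23 September 2026, github.com/openai/math.

\bibitem[Rob98]{robertson} G. Robertson, \emph{Crofton formulae and geodesic
distance in hyperbolic spaces}, J. Lie Theory \textbf{8} (1998), 163--172.

\bibitem[RS16]{rs} M. Rudnev and J. M. Selig, \emph{On the use of the Klein
quadric for geometric incidence problems in two dimensions}, SIAM J. Discrete
Math. \textbf{30} (2016), 934--954.

\bibitem[She14]{sheffer} A. Sheffer, \emph{Distinct distances: open problems and
current bounds}, arXiv:1406.1949.

\bibitem[ST01]{st} J. Solymosi and Cs. D. T\'oth, \emph{Distinct distances in the
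plane}, Discrete Comput. Geom. \textbf{25} (2001), 629--634.

\bibitem[Tao11]{tao} T. Tao, \emph{Lines in the Euclidean group $SE(2)$}, blog
post, 2011.

\bibitem[Zag93]{zagier} D. Zagier, \emph{Algebraic numbers close to both $0$ and
$1$}, Math. Comp. \textbf{61} (1993), 485--491.

\end{thebibliography}

\end{document}
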